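\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title{Large partial spreads of $\PG(3,q)$ and the completion of\\ Andr\'e/Bruck-Bose nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q$ be a power of the prime $p$. We prove that a partial spread of $\PG(3,q)$ with $q^2+1-\delta$ lines extends to a spread whenever $\delta\le (q+1)/2$ or $\delta\le q-q/p-4\sqrt q$. Maximal partial spreads with $\delta=q-1$ are known for all $q>3$. Hence this determines the order of magnitude of the smallest deficiency of a proper maximal partial spread for all $q$, and shows that the value conjectured by Bruen and Thas in 1976 is asymptotically correct as $p\to\infty$. The earlier lower bounds were of order $\sqrt q$ for square $q$, and $(q+3)/2$ for prime $q$.
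\end{abstract}

\section{Preliminaries}

In the {\em Andr\'e/Bruck-Bose representation} \cite{Andre,BruckBose}, or {\em ABB-representation}, a spread of $\PG(3,q)$ gives a translation plane of order $q^2$, and a partial spread gives a net. Rottey, Sheekey and Van de Voorde \cite{RSV} studied how subgeometries of a Desarguesian plane appear in this representation. Subgeometries also play a central part in one of the oldest questions about it, which is our subject: how many lines force a partial spread to extend to a spread, and hence its net to extend to a translation plane?

A partial spread with $q^2+1-\delta$ lines has {\em deficiency} $\delta$. It is {\em maximal} if no line can be added to it. Write $\delta(q)$ for the smallest positive deficiency of a maximal partial spread of $\PG(3,q)$. The constructions in \cite{Bruen,BruenThas,Freeman} show that $\delta(q)\le q-1$ for $q>3$, and Bruen and Thas \cite{BruenThas} conjectured that this is best possible. Heden \cite{Heden} showed that the conjecture fails for $q=7$, where the deficiency $5$ occurs.

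Mesner \cite{Mesner} proved that $\delta(q)\ge\sqrt q+1$. The later lower bounds rest on the observation of Bruen \cite{Bruen} that the uncovered points meet certain planes in non-trivial blocking sets of size $q+\delta$ (see also \cite{BM}). For odd primes, the theorem of Blokhuis \cite{Blokhuis} then gives $\delta(p)\ge(p+3)/2$. When $\Fq$ has a large subfield, much smaller blocking sets exist. Metsch and Storme \cite{MS} showed that, for square $q>4$ and small $\delta$, the uncovered points would have to form a union of at least two Baer subgeometries. For cubes, projected subgeometries arise in the same way \cite{MS,FS}. To our knowledge it has remained open whether these configurations occur. They have the correct intersection numbers with planes, so even the recent classification of small blocking sets by Sziklai \cite{Sziklai} does not exclude them by itself.

We prove the following.

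\begin{theorem}\label{main}
Let $q$ be a power of the prime $p$, and let $\cS$ be a maximal partial spread of $\PG(3,q)$ of deficiency $\delta>0$. Then
\begin{itemize}
\item[{\rm(a)}] $\delta\ge \dfrac q2+1$,
\item[{\rm(b)}] $\delta> q-\dfrac qp-4\sqrt q$.
\end{itemize}
\end{theorem}

So $\delta(q)$ has order of magnitude $q$ for all $q$, and $\delta(q)/q\to1$ as $p\to\infty$. In particular, for primes $p>3$ we have $p-4\sqrt p-1<\delta(p)\le p-1$. Part (a), rounded up, is attained for $q=4,5,7$. We do not determine $\delta(q)$ exactly, and for fixed $p$ a factor $1-1/p$ remains between (b) and the constructions (see Remark \ref{limits}).

The plan is as follows. Subsections \ref{holes} and \ref{forms} collect the counting facts and the algebraic tools. In Section \ref{powersums} we derive a power sum identity for the uncovered points, and use it to prove (a). In Section \ref{cones} we let the point from which this identity is viewed vary, and prove (b). Section \ref{nets} gives the consequences for nets and translation planes.

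\subsection{Holes and rich planes}\label{holes}

A {\em partial spread} $\cS$ of $\PG(3,q)$ is a set of pairwise disjoint lines. A point on no line of $\cS$ is a {\em hole}, and the set of holes is denoted by $\cH$. If $\cS$ has deficiency $\delta$, then $|\cH|=\delta(q+1)$. For a line $\ell$ we put $w(\ell)=|\ell\cap\cH|$. A plane contains at most one line of $\cS$, and we call it {\em rich} if it contains none. The next lemma is classical \cite{Mesner,Bruen}.

\begin{lemma}\label{count}
Let $\cS$ be a partial spread of deficiency $\delta$.
\begin{itemize}
\item[{\rm(i)}] A rich plane contains $q+\delta$ holes, and any other plane contains $\delta$ holes.
\item[{\rm(ii)}] A line $\ell$ lies in exactly $w(\ell)$ rich planes.
\item[{\rm(iii)}] A point which is not a hole lies in exactly $\delta$ rich planes.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) holds because a line of $\cS$ which is not contained in a given plane covers exactly one of its points.

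If $\ell$ lies in $a$ rich planes, then counting holes in the planes through $\ell$ gives $(q+1)\delta+qa=|\cH|+q\,w(\ell)$. Hence $a=w(\ell)$.

A covered point lies in the $q+1$ planes through its own line of $\cS$, and spans one further plane with each of the other $q^2-\delta$ lines of $\cS$. These planes are distinct, and the remaining $\delta$ planes through the point are rich.
\end{proof}

In Sections \ref{powersums} and \ref{cones} we assume that $\cS$ is maximal and that $1\le\delta\le q$, and we put
\[
r=q-\delta .
\]
By Lemma \ref{count}(ii) there are rich planes. We fix one, say $\pi$, and write $B=\pi\cap\cH$. Every line contains a covered point, so Lemma \ref{count} gives
\begin{equation}\label{block}
|B|=q+\delta,\qquad 1\le |\ell\cap B|\le\delta\quad\text{for every line $\ell$ of $\pi$.}
\end{equation}
In particular $\delta\ge2$. A line of $\pi$ with exactly one point of $B$ is a {\em tangent}. If $P\in\pi\setminus B$, then the $q+1$ lines of $\pi$ through $P$ share $q+\delta$ points of $B$, where $q+2\le q+\delta\le 2q$. So at least one and at most $q$ of these lines are tangents.

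\subsection{Forms over finite fields}\label{forms}

Let $\K$ be the algebraic closure of $\Fq$. A {\em form} is a homogeneous polynomial over $\K$. We identify a line or a plane with a linear form defining it. For vectors of length three, $a\cdot b$ and $a\times b$ are the usual products and $[a,b,c]=(a\times b)\cdot c$. The vector obtained by raising the entries of $a$ to the power $q$ is $a^{(q)}$.

\begin{result}{\rm\cite{MR}}\label{ideal}
The ideal generated by the ternary forms which vanish at all points of $\PG(2,q)$ is generated by the three entries of $X\times X^{(q)}$. In particular, no non-zero form of degree at most $q$ vanishes at all these points.
\end{result}

The {\em Hasse derivatives} of a polynomial $c(u,v)$ are defined by
\[
c(u+\alpha,v+\beta)=\sum_{a,b}\alpha^a\beta^b\,D_u^{(a)}D_v^{(b)}c(u,v).
\]
We will also use the case of Lucas' theorem which says that $\binom{e}{p^i}$ is congruent modulo $p$ to the coefficient of $p^i$ in the base $p$ expansion of $e$.

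\section{The power sums of the holes}\label{powersums}

\subsection{An identity in a rich plane}

Points of $\PG(3,q)$ are represented by vectors over $\Fq$. The value of a form of degree $q-1$ at a point does not depend on the vector chosen. The following lemma is an instance of the familiar relation between geometric codes and Reed--Muller codes \cite{DGM}.

\begin{lemma}\label{moments}
For every form $M$ of degree $q-1$ in four variables, $\sum_{x\in\cH}M(x)=0$.
\end{lemma}
\begin{proof}
Let $W$ be a subspace of $\Fq^4$ of dimension at least $2$. In coordinates on $W$, each monomial of $M$ has an exponent $i<q-1$, and $\sum_{a\in\Fq}a^i=0$ for such $i$. Hence $\sum_{v\in W}M(v)=0$. Each projective point of $W$ contributes $q-1$ equal terms, so the sum of $M$ over these points is also zero. Now subtract the sums over the lines of $\cS$ from the sum over $\PG(3,q)$.
\end{proof}

\begin{remark}
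The intersection numbers with planes see Lemma \ref{moments} only for powers of linear forms, and these do not span all forms of degree $q-1$ unless $q$ is prime. For example, let $q=q_0^2$ with $q_0\ge3$. The subgeometry $\PG(3,q_0)$ has the intersection numbers of Lemma \ref{count}(i), with $\delta=q_0+1$. However, the sum of
$(X_0X_1X_2X_3^{q_0-2})^{q_0-1}$ over its points is $(q_0-1)^3=-1$, so it is not the set of holes of a partial spread.
\end{remark}

For a point $P\in\pi\setminus B$, define the form
\[
F_P=\prod_{P\in\ell\subset\pi}\ell^{\,w(\ell)-1}
\]
on $\pi$. It has degree $\delta-1$. For $x\in B$, we have $F_P(x)\ne0$ if and only if the line $Px$ is a tangent.

\begin{lemma}\label{planeidentity}
For every $P\in\pi\setminus B$ and every form $m$ of degree $r$ on $\pi$,
\[
\sum_{x\in B}F_P(x)\,m(x)=0 .
\]
\end{lemma}
\begin{proof}
Let $\Phi$ be the product of the $\delta-1$ rich planes through $P$ other than $\pi$. If $x$ is a hole outside $\pi$, then by Lemma \ref{count}(ii) the line $Px$ lies in a rich plane, which is not $\pi$. So $\Phi(x)=0$. Again by Lemma \ref{count}(ii), a line $\ell$ of $\pi$ through $P$ lies in $w(\ell)-1$ of the factors of $\Phi$. So $\Phi$ restricts on $\pi$ to a non-zero multiple of $F_P$. Extend $m$ to a form in four variables and apply Lemma \ref{moments} to $\Phi m$.
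\end{proof}

\subsection{The first bound}

The next lemma is a standard fact about sets with the Cayley--Bacharach property (compare \cite{BCD}).

\begin{lemma}\label{CB}
Let $\cT$ be a non-empty set of at most $2r+1$ points of a projective plane. Suppose that there are non-zero constants $\gamma_x$ with $\sum_{x\in\cT}\gamma_x m(x)=0$ for all forms $m$ of degree $r$. Then some line contains at least $r+2$ points of $\cT$.
\end{lemma}
\begin{proof}
Suppose not, and fix $x\in\cT$. The lines through $x$ divide $\cT\setminus\{x\}$ into classes of size at most $r$. List these points class by class as $y_1,\ldots,y_N$, where $N\le 2r$. For $1\le i\le r$, the points $y_i$ and $y_{i+r}$ lie in different classes if both exist. Hence there is a line which misses $x$ and contains those of $y_i,y_{i+r}$ that exist. The product of these $r$ lines vanishes on $\cT\setminus\{x\}$ but not at $x$, a contradiction.
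\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}(a)}]
Suppose that $\delta\le(q+1)/2$. Choose $P\in\pi\setminus B$, and let $\cT$ be the set of points $x\in B$ for which $Px$ is a tangent. Then $1\le|\cT|\le q\le 2r+1$. By Lemmas \ref{planeidentity} and \ref{CB}, some line contains at least $r+2$ points of $B$. Since $r+2>\delta$, this contradicts \eqref{block}. Hence $\delta\ge q/2+1$.
\end{proof}

\section{The cones of a rich plane}\label{cones}

In this section we identify $\pi$ with $\PG(2,q)$, embedded in $\PG(2,\K)$, and fix a vector for each point of $B$.

\subsection{Cone systems}

\begin{definition}
A {\em cone system of order $\rho$} is a family $(c_x)_{x\in B}$ of ternary forms of degree $\delta$, not all zero, with the following properties.
\begin{itemize}
\item[(C1)] $c_x(Y+\lambda x)=c_x(Y)$ for all $x\in B$ and $\lambda\in\K$.
\item[(C2)] $c_x(y)=0$ for all $x,y\in B$.
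\item[(C3)] $\sum_{x\in B}m(x)\,c_x(Y)$ is the zero polynomial for every form $m$ of degree $\rho$.
\end{itemize}
Its {\em support} is the set of points $x$ with $c_x\neq0$.
\end{definition}

By (C1) and (C2), the form $c_x(Y)$ is divisible by $[x,y,Y]$ for every $y\in B\setminus\{x\}$. The definition is invariant under linear changes of coordinates over $\K$. We may also multiply the vector of a point $x$ by $\lambda\in\K^*$, provided that we divide $c_x$ by $\lambda^\rho$. This freedom will be used to pass to affine coordinates.

The construction below starts from the usual decomposition of the R\'edei polynomial of a blocking set \cite{Blokhuis,Szonyi}.

\begin{lemma}\label{existence}
There exists a cone system of order $r$.
\end{lemma}
\begin{proof}
By \eqref{block}, the form $\prod_{y\in B}(\xi\cdot y)$ vanishes at every $\xi\in\Fq^3$. By Result \ref{ideal},
\[
\prod_{y\in B}(\xi\cdot y)=(\xi\times\xi^{(q)})\cdot f(\xi)
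\]
for some triple $f$ of forms of degree $\delta-1$. Define
\[
F(X,Y)=f(X\times Y)\cdot Y,
\]
which has degree $\delta-1$ in $X$ and degree $\delta$ in $Y$. Let $P$ be a non-zero vector of $\Fq^3$, and substitute $\xi=X\times P$. Since $(X\times P)\times(X^{(q)}\times P)=[X,X^{(q)},P]\,P$, we obtain
\[
\prod_{y\in B}[X,P,y]=[X,X^{(q)},P]\,F(X,P).
\]
Up to a non-zero constant, $[X,X^{(q)},P]$ is the product of the $q+1$ lines of $\pi$ through $P$. Therefore $F(X,P)$ is a non-zero multiple of $F_P(X)$ if $P\notin B$, and is the zero polynomial if $P\in B$.

Put $c_x(Y)=F(x,Y)$ for $x\in B$. Then (C2) holds, and $c_x\neq0$ whenever $x$ lies on a tangent. Next,
\[
c_x(Y+\lambda x)-c_x(Y)=\lambda\, f(x\times Y)\cdot x=(-1)^{\delta-1}\lambda\,F(Y,x)=0,
\]
which is (C1). Finally, let $m$ have degree $r$. The form $\sum_{x}m(x)c_x(Y)$ vanishes at the points of $B$ by (C2), and at the other points of $\pi$ by Lemma \ref{planeidentity}. Its degree is $\delta\le q$, so it is zero by Result \ref{ideal}.
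\end{proof}

\subsection{Dividing by a secant}

The following lemma is the main step. It says that (C3) survives division by the lines through a point of $B$.

\begin{lemma}\label{divide}
Let $\delta<q$, let $(c_x)$ be a cone system of order $\rho$, and let $y\in B$. Suppose that the support of $(c_x)$ lies on a curve $G=0$ of degree $d\geq 1$ which has multiplicity at most $1$ at $y$, and that
\[
\rho\ge \frac qp+d .
\]
Then, for every form $m$ of degree $\rho+1$ which has multiplicity at least $2$ at $y$,
\[
\sum_{x\in B\setminus\{y\}}m(x)\,\frac{c_x(Y)}{[x,y,Y]}=0 .
\]
\end{lemma}
\begin{proof}
Choose coordinates over $\K$ in which $y=(0,1,0)$ and every other point of $B$ has the form $x=(t_x,s_x,1)$. Put $Y=(u,v,1)$. All sums over $x$ in this proof run over $B\setminus\{y\}$. By (C1), $c_x$ is a homogeneous polynomial of degree $\delta$ in $u-t_x$ and $v-s_x$. By (C2),
\[
c_x=(u-t_x)\,b_x
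\]
for a polynomial $b_x\in\K[u,v]$ of degree at most $\delta-1$. Note that $[x,y,Y]=t_x-u$.

Forms of degree $n$ with multiplicity at least $\mu$ at $y$ correspond to polynomials in $t,s$ of total degree at most $n$ and of degree at most $n-\mu$ in $s$. So (C3), applied to forms vanishing at $y$, gives
\begin{equation}\label{star}
\sum_x t_x^i s_x^j\,c_x=0\qquad\text{for } i+j\le\rho,\quad j\le\rho-1 .
\end{equation}
Put $L_j=\sum_x s_x^j\,b_x\in\K[u,v]$ for $0\le j\le\rho-1$. Since $t_xb_x=ub_x-c_x$, induction on $i$ and \eqref{star} give
\begin{equation}\label{reduce}
\sum_x t_x^is_x^j\,b_x=u^iL_j\qquad\text{for } i+j\le\rho+1,\quad j\le\rho-1 .
\end{equation}
It therefore suffices to show that all $L_j$ are zero. Suppose that they are not, and let $e$ be the largest degree in $v$ of any of them. Then $0\le e\le\delta-1$.

\medskip\noindent
{\em The degree $e$ is attained early.} Write $G(t,s,1)=\sum_{i=0}^{d'}G_i(t)s^i$ with $G_{d'}\neq0$. By the assumption on the multiplicity, $d'\in\{d-1,d\}$. If $d'\le j\le\rho-1$, then $s^{j-d'}G(t,s,1)$ has total degree at most $\rho$ and degree $j$ in $s$. It vanishes at every $x$ with $b_x\neq0$. Hence \eqref{reduce} gives
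\[
\sum_{i=0}^{d'}G_i(u)\,L_{j-d'+i}=0 .
\]
The coefficients $G_i(u)$ do not involve $v$, so the degree in $v$ of $L_j$ does not exceed that of all its predecessors. It follows that some $L_j$ with $j\le d-1$ has degree $e$ in $v$. We fix this $j$.

\medskip\noindent
{\em The digits of $e$.} Let $1\le k\le q/p$, so that $j+k\le\rho-1$. By homogeneity,
\[
c_x\bigl(u+\varepsilon(u-t_x),\,v+\varepsilon(v-s_x)\bigr)=(1+\varepsilon)^\delta c_x(u,v).
\]
Compare the coefficients of $\varepsilon^k$ and divide by $u-t_x$. This gives
\[
(v-s_x)^kD_v^{(k)}b_x+\sum_{a=1}^{k}(u-t_x)^{a-1}(v-s_x)^{k-a}D_u^{(a)}D_v^{(k-a)}c_x=\binom{\delta}{k}b_x .
\]
Multiply by $s_x^j$ and sum over $x$. For $a\geq 1$, the factor $s_x^j(u-t_x)^{a-1}(v-s_x)^{k-a}$ has degree at most $j+k-1\le\rho-2$ in $t_x,s_x$. Applying $D_u^{(a)}D_v^{(k-a)}$ to the identities \eqref{star}, we see that these terms sum to zero. What remains is
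\[
\sum_{i=0}^k(-1)^i\binom ki v^{k-i}D_v^{(k)}L_{j+i}=\binom\delta k L_j .
\]
The term with index $i$ has degree at most $e-i$ in $v$. Comparing the coefficients of $v^e$, we obtain
\[
\binom ek\equiv\binom\delta k\pmod p .
\]
Taking $k=1,p,\ldots,q/p$ shows that $e$ and $\delta$, which are both less than $q$, have the same digits in base $p$. This contradicts $e\le\delta-1$.
\end{proof}

\subsection{The second bound}

We now turn Lemma \ref{divide} into a statement about residues. The use of traces to recover a curve is modelled on the converse of Abel's theorem \cite{Griffiths}. For the link between vanishing power sums and curves of low degree in finite planes, see also \cite{BallGacs}.

\begin{proof}[Proof of Theorem {\rm\ref{main}(b)}]
Suppose that $r\ge q/p+4\sqrt q$. In particular $\delta<q$.

\medskip\noindent
{\em Step 1: a cone system supported on smooth points of a curve.} Take a cone system of order $r$ (Lemma \ref{existence}), and let $G$ be a non-zero form of least degree $d$ vanishing on its support. No non-zero form of degree $d-1$ vanishes on the support, so $\binom{d+1}2\le|B|<2q$. Hence $d<2\sqrt q$.

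By minimality, $G$ is not a $p$-th power, so it has a non-zero partial derivative $G'$. Again by minimality, $G'$ does not vanish on the whole support. Multiplying the form attached to each $x$ by $G'(x)$, we obtain a cone system $(c_x)$ of order
\[
\rho=r-d+1>\frac qp+d .
\]
Its support $E$ consists of points at which the curve $G=0$ has multiplicity $1$.

Choose a point $P\in\PG(2,\K)$ which is on no line joining two points of $B$, and for which $G(P)\neq0$ and $c_x(P)\neq0$ for all $x\in E$. Choose new coordinates in which $P=(0,1,0)$ and every point of $B$ has the form $x=(t_x,s_x,1)$. The $t_x$ are then distinct, and $[x,y,P]=t_y-t_x$. Put $\gamma_x=c_x(P)$ and define the rational functions
\[
A_j(t)=\sum_{x\in E}\frac{\gamma_x\,s_x^{\,j}}{t-t_x}\qquad(j\ge0).
\]
Note that $A_0\neq0$.

\medskip\noindent
{\em Step 2: the $A_j$ form a geometric progression.} For $1\le j\le d-1$ we have
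\[
A_0A_{j+1}-A_1A_j=\sum_{\{x,y\}\subset E}\frac{\gamma_x\gamma_y\,(s_x-s_y)(s_x^j-s_y^j)}{(t-t_x)(t-t_y)},
\]
where the sum runs over unordered pairs of distinct points. This function vanishes at infinity and has at most simple poles, at the $t_y$ with $y\in E$. The polynomial $(s-s_y)(s^j-s_y^j)$ has degree at most $d\le\rho+1$ and is divisible by $(s-s_y)^2$. So Lemma \ref{divide}, evaluated at $Y=P$, says that the residue at $t_y$ is zero. Hence $A_0A_{j+1}=A_1A_j$. Writing $\sigma=A_1/A_0$, we get
\[
A_j=\sigma^jA_0\qquad(0\le j\le d).
\]
Comparing the residues of $A_1$ and $A_0$ gives $\sigma(t_x)=s_x$ for all $x\in E$.

\medskip\noindent
{\em Step 3: the set $E$ is collinear.} Write $G(t,s)$ for $G(t,s,1)$. Since $G$ vanishes on $E$, Step 2 gives
\[
A_0(t)\,G(t,\sigma(t))=\sum_{x\in E}\gamma_x\,\frac{G(t,s_x)}{t-t_x}=\sum_{x\in E}\gamma_x\,\frac{G(t,s_x)-G(t_x,s_x)}{t-t_x}.
\]
The last quotient is a polynomial in $t,t_x,s_x$ of degree at most $d-1\le\rho$. So the sum is zero by (C3), and $G(t,\sigma(t))=0$.

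As $G(P)\neq0$, the coefficient of $s^d$ in $G(t,s)$ is a non-zero constant. Thus $\sigma$ is integral over $\K[t]$, and so it is a polynomial. If its degree were at least $2$, then the term in $\sigma^d$ would have larger degree than all other terms of $G(t,\sigma(t))$. Hence $\deg\sigma\le1$, and $E$ lies on the line $\ell$ with equation $s=\sigma(t)$.

\medskip\noindent
{\em Step 4: the contradiction.} A line of $\PG(2,\K)$ with two points of $B$ is defined over $\Fq$. So \eqref{block} gives $|E|\le|\ell\cap B|\le\delta$ and $|B\setminus\ell|\ge q$. For $y\in B\setminus\ell$, apply Lemma \ref{divide} to the curve $\ell$ and to the polynomial
\[
\bigl(s-\sigma(t)-s_y+\sigma(t_y)\bigr)^2,
\]
homogenised to degree $\rho+1$. This polynomial has multiplicity $2$ at $y$ and takes a constant non-zero value on $E$. Evaluating at $Y=P$ gives $A_0(t_y)=0$.

Thus the non-zero function $A_0$ has at least $q$ distinct zeros in $\K$. But its numerator has degree less than $|E|\le\delta<q$, a contradiction.
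\end{proof}

\section{The completion of nets in the ABB-representation}\label{nets}

Embed $\PG(3,q)$ in $\PG(4,q)$ as the hyperplane $H_\infty$. For a partial spread $\cS$ of $H_\infty$, let $A(\cS)$ be the incidence structure formed by the points outside $H_\infty$ and the planes which meet $H_\infty$ exactly in a line of $\cS$. It is a net of order $q^2$ with $|\cS|$ parallel classes, and it is a translation plane when $\cS$ is a spread. The general completion theorems of Bruck \cite{Bruck} and Metsch \cite{Metsch} apply to such a net up to a deficiency of order $q^{2/3}$. Put
\[
\Delta(q)=\max\Bigl\{\frac{q+1}2,\ q-\frac qp-4\sqrt q\Bigr\}.
\]

\begin{corollary}\label{completion}
A partial spread $\cS$ of $\PG(3,q)$ of deficiency $\delta\le\Delta(q)$ is contained in a unique spread. Hence $A(\cS)$ extends to a translation plane whose kernel contains $\Fq$. Moreover, every additive subgroup of $\Fq^4$ of order $q^2$ whose non-zero vectors all represent holes of $\cS$ is the underlying vector space of one of the $\delta$ added lines.
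\end{corollary}
\begin{proof}
A maximal partial spread containing $\cS$ has deficiency at most $\Delta(q)$, so it is a spread by Theorem \ref{main}. Let $W_1,\ldots,W_\delta$ be the vector spaces of the added lines, and note that $\delta\le q$.

Let $W$ be a subgroup as in the statement. The subgroups $W\cap W_i$ cover $W$ and meet pairwise trivially. Let $W\cap W_1$ be the largest of them, of order $a$. Then $\delta(a-1)\ge q^2-1$, so $a>q$. If $W\neq W_1$, then some coset of $W\cap W_1$ in $W$ is disjoint from $W_1$. It meets each of the other $W_i$ in at most one element, so $a\le\delta-1$, a contradiction. Hence $W=W_1$. This proves the last statement, and uniqueness follows from it.
\end{proof}

\begin{corollary}
Consider a translation plane of order $q^2$, given by a partition of the additive group of $\Fq^4$ into $q^2+1$ subgroups of order $q^2$. If all but at most $\Delta(q)$ of these subgroups are $\Fq$-subspaces, then all of them are.
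\end{corollary}
\begin{proof}
Apply Corollary \ref{completion} to the partial spread formed by the subgroups that are $\Fq$-subspaces.
\end{proof}

Under the Klein correspondence, Corollary \ref{completion} also says that a partial ovoid of the hyperbolic quadric $Q^+(5,q)$ with at least $q^2+1-\Delta(q)$ points lies in a unique ovoid.

\begin{remark}\label{limits}
The two error terms in Theorem \ref{main}(b) have different origins. The term $4\sqrt q$ is the cost of a curve through $B$. The term $q/p$ enters only in Lemma \ref{divide}, where derivatives of order $q/p$ are needed to read the last digit of $e$. We do not know whether $\delta(q)/q\to1$ also holds for fixed $p$, nor whether $\delta(q)=q-1$ for all sufficiently large $q$. Heden's example shows that the latter statement needs some lower bound on $q$.
\end{remark}

\end{document}
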